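\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\ZZ{\mathbb Z}
\def\FF{\mathbb F}
\def\RR{\mathcal R}
\def\PP{\mathfrak P}
\def\Ot{\widetilde O}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\begin{document}

\title[Testing for Wolstenholme and Wilson primes]{Testing for Wolstenholme and Wilson primes below the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $p$ be a prime, let $n<p$, and fix $k,r\ge1$. We compute $\sum_{j\le n}z^j/j^k$ modulo $p^r$ in deterministic time $p^{1/3+o(1)}$, and $n!$ modulo $p^r$ in expected time $O(p^{1/3+\varepsilon})$. Hence every prime can be tested for the Wolstenholme and Wilson properties within these bounds. The second bound uses the recently proved zero-free half-plane for Dirichlet $L$-functions; without it we obtain $p^{4/9+o(1)}$.
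\end{abstract}

\maketitle

\section{Introduction}

The theorems of Wolstenholme and Wilson state that for a prime $p>3$,
$$
\binom{2p-1}{p-1}\equiv1\pmod{p^3},\qquad (p-1)!\equiv-1\pmod p.
$$
One calls $p$ a {\it Wolstenholme prime} if the first congruence holds modulo $p^4$, which means that $p$ divides the numerator of the Bernoulli number $B_{p-3}$. One calls $p$ a {\it Wilson prime} if the second holds modulo $p^2$. Extensive searches \cite{BHMT,CGH} have found only $16843$, $2124679$ of the first kind and $5$, $13$, $563$ of the second. Costa, Gerbicz and Harvey \cite{CGH} showed that the Wilson test takes polynomial time on average when all primes up to a bound are treated together. For a single prime, the standard bound for both tests is $p^{1/2+o(1)}$, given by the baby-step/giant-step method \cite{CC,BGS}.

Recently, Tal \cite{Tal} gave a quantum algorithm for $n!$ modulo $p^2$ whose exponent is less than $1/2$, provided that $p-1$ has a divisor of suitable size. He conjectured that this hypothesis can be removed, and he left higher powers of $p$ as an open problem.

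We answer both questions with a classical algorithm, and we also lower the exponent of the Wolstenholme test. The quantities that we compute are
\begin{equation}\label{goal}
\sum_{j=1}^n\frac{z^j}{j^k}\qquad\text{and}\qquad n!\pmod{p^r},
\end{equation}
for fixed $k,r$, every prime $p$ and every $n<p$. The sum is found deterministically in time $p^{1/3+o(1)}$. The factorial is found by a Las Vegas algorithm (randomized, with an answer that is always correct) in expected time $O(p^{1/3+\varepsilon})$. The latter exponent depends on the zero-free half-plane of \cite{OAI}, which enters only in the choice of an auxiliary modulus. Burgess's estimate \cite{Bu} in its place gives $p^{4/9+o(1)}$.

Our method rests on congruences for sums truncated near the points $ip/q$, where $q$ is about $p^{1/3}$. For harmonic sums they come from the logarithm of $1-X$ modulo $X^q-z$. For the sums $\sum_k\binom{2k}{k}(t/4)^k$ they come from a solution of a Pell-type equation on the curve $y^2=1-tx^q$. Modulo $p^r$ each congruence contains several unknown quantities. However, neighbouring truncation points are joined by sums of length only $O(p/q)$, and a bounded number of neighbours suffices to solve for the unknown that we want.

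Several ingredients have been used before. Reaching a point $ip/q$ algebraically and finishing with baby steps and giant steps is the strategy of \cite{Tal}, where $q\mid p-1$ and the algebraic input is a Jacobi sum. The evaluation of $\sum_{j\le p/q}1/j$ modulo $p$ by roots of unity or by linear recurrences is well known (see \cite{Do,Tal}), and its $p$-adic form goes back to Diamond \cite{Di}. Our work on the curve adapts the algorithms of Cantor \cite{Ca} and Miller \cite{Mi} to $\ZZ/p^r\ZZ$. The idea of carrying a logarithmic derivative through such a computation appears in R\"uck \cite{Ru}.

Section~\ref{S2} treats the sums in \eqref{goal}. In Section~\ref{S3} we prove the congruences attached to the curve, and in Section~\ref{S4} we solve them to obtain factorials. Section~\ref{S5} returns to the two tests.

\section{Results on harmonic sums}\label{S2}

The precision $r$ and the weight $k$ are fixed throughout. We assume that $p$ is sufficiently large in terms of the fixed parameters, since the remaining primes can be handled directly. Time is measured in bit operations, and $\Ot(X)$ means $O(X\log^cp)$, with constants that may depend on the fixed parameters. We write $v$ for the $p$-adic valuation and $H_n(k)=\sum_{j=1}^nj^{-k}$.

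We take the following standard facts for granted.
\begin{enumerate}
\item[(i)] (\cite[Chapters 8--11]{GG}) For polynomials of degree at most $d=p^{O(1)}$ over $\ZZ/p^r\ZZ$, multiplication and division by a monic polynomial take time $\Ot(d)$. Over $\FF_p$, so does the computation of a gcd, or of the row of the extended Euclidean algorithm where the remainder first drops below a given degree.

\item[(ii)] (\cite{CC,BGS}) Let $a,b$ be polynomials of degree at most one over $\ZZ/p^r\ZZ$ and let $1\le L\le p$. Suppose that $b(0),\dots,b(L-1)$ are units, and put $u_m=\prod_{l<m}a(l)/b(l)$. Then $u_L$ and $u_0+\dots+u_L$ can be computed deterministically in time $\Ot(\sqrt L)$.

\item[(iii)] (Gauss congruences) If $f$ is a unit of $\ZZ_p[[x]]$ and $xf'/f=\sum c_Mx^M$, then $c_{pM}\equiv c_M\pmod{pM\ZZ_p}$. It suffices to check this for $f=1-bx^d$.
\end{enumerate}

For $s\in\ZZ_p$, let $s_*^{-k}$ be $s^{-k}$ if $s$ is a unit, and $0$ otherwise. For an integer $z\not\equiv0,1\pmod p$ we define
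$$
\Phi_k(s)=\lim_{R\to\infty}\frac1{1-z^{p^R}}\sum_{m=0}^{p^R-1}z^m(s+m)_*^{-k},
$$
an integral against the measure used by Koblitz \cite{Ko}. Modulo $p^R$ the sequence $(s+m)_*^{-k}$ has period $p^R$. Hence the limit exists and is congruent to its $R$th term modulo $p^R$. It follows that, for integers $L\ge0$ and for $h\in p\ZZ_p$,
\begin{align}
\Phi_k(s)-z^L\Phi_k(s+L)&=\sum_{m=0}^{L-1}z^m(s+m)_*^{-k},\label{shift}\\
\Phi_1(s-h)&=\sum_{l\ge0}h^l\Phi_{l+1}(s).\label{taylor}
\end{align}

\begin{lemma}\label{L1}
Let $R$ be fixed and $1\le q<p$. The $q$ numbers $\Phi_1(a/q)$, $0\le a<q$, can be computed modulo $p^R$ in total time $\Ot(q)$.
\end{lemma}

\begin{proof}
Define $E\in\ZZ[[X]]$ by $(1-X)^p/(1-X^p)=1+pE$. Taking logarithms gives $\sum_jj_*^{-1}X^j=-p^{-1}\log(1+pE)$. Therefore, for $p>R+1$,
$$
\frac1{1-X^{qp^R}}\sum_{j=0}^{qp^R-1}j_*^{-1}X^j\equiv\sum_{m=1}^R\frac{(-1)^mp^{m-1}}mE^m\pmod{p^R}.
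$$
After clearing denominators this is a congruence between polynomials. Both $1-X^{qp^R}$ and $1-X^p$ are invertible in $(\ZZ/p^R\ZZ)[X]/(X^q-z)$, because they divide $1-z^{p^R}$ there. So the congruence holds in this ring, where its left side equals
$$
\sum_{a=0}^{q-1}\frac{X^a}{1-z^{p^R}}\sum_{m=0}^{p^R-1}z^m(a+qm)_*^{-1}=\frac1q\sum_{a=0}^{q-1}\Phi_1(a/q)X^a.
$$
To evaluate the right side, we compute $(1-X)^p-(1-X^p)$ modulo $p^{R+1}$ and $X^q-z$ by repeated squaring, divide by $p$, and multiply by $(1-X^p)^{-1}=(1-z^p)^{-1}\sum_{l<q}X^{pl}$. By (i), everything takes time $\Ot(q)$.
\end{proof}

\begin{theorem}\label{T1}
There is a deterministic algorithm which, given a prime $p$, an integer $0\le n<p$ and a residue $z$ modulo $p^r$, computes $\sum_{j=1}^nz^j/j^k$ modulo $p^r$ in time $\Ot(p^{1/3})$.
\end{theorem}

\begin{proof}
Suppose first that $z\not\equiv0,1\pmod p$. By \eqref{shift} the sum equals $\Phi_k(0)-z^{n+1}\Phi_k(n+1)$, so we need $\Phi_k(b)$ modulo $p^r$ for an integer $0\le b\le p$.

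Put $R=r+k-1$ and $q=\lceil p^{1/3}\rceil$, and let $i$ run through the $R$ largest integers not exceeding $bq/p$. For each of them write
$$
b-\frac{ip}q=L+\frac aq,\qquad 0\le a<q,\quad 0\le L<\frac{Rp}q,
$$
with integers $a,L$. By \eqref{shift}, $\Phi_1(b-ip/q)$ is obtained from $\Phi_1(a/q)$ and a sum of length $L$. At most one denominator in that sum is divisible by $p$, and (ii) applies on either side of it. Together with Lemma~\ref{L1}, this gives the $R$ values $\Phi_1(b-ip/q)$ modulo $p^R$ in time $\Ot(q+\sqrt{p/q})=\Ot(p^{1/3})$. By \eqref{taylor},
$$
\Phi_1\Bigl(b-\frac{ip}q\Bigr)\equiv\sum_{l=0}^{R-1}\Bigl(\frac iq\Bigr)^lp^l\Phi_{l+1}(b)\pmod{p^R}.
$$
This is a Vandermonde system with nodes that are distinct modulo $p$. Solving it gives $p^{k-1}\Phi_k(b)$ modulo $p^R$, that is, $\Phi_k(b)$ modulo $p^r$.

If $p\mid z$, only the terms with $j<r$ matter. If $z\equiv1\pmod p$, we use
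$$
\sum_{j\le n}\frac{z^j}{j^k}=2^{1-k}\sum_{j\le n/2}\frac{(z^2)^j}{j^k}-\sum_{j\le n}\frac{(-z)^j}{j^k}.
$$
The last sum belongs to the first case, and the recursion ends after $O(\log p)$ steps.
\end{proof}

For $0\le n<p$ put $Z_n(X)=\prod_{j=1}^n(1+pX/j)$. Modulo $p^r$ this polynomial has degree less than $r$, and Newton's identities express its coefficients through $H_n(1),\dots,H_n(r-1)$. This proves the following.

\begin{corollary}\label{C1}
The polynomial $Z_n(X)$ can be computed modulo $p^r$ in deterministic time $\Ot(p^{1/3})$.
\end{corollary}

We shall use it through two identities. Grouping the factors in blocks of length $p$ gives, for $K\ge0$ and $0\le n<p$,
\begin{equation}\label{block}
(pK+n)!=p^KK!\,(p-1)!^K\,n!\,Z_n(K)\prod_{l<K}Z_{p-1}(l).
\end{equation}
Next let $0\le n\le(p-3)/2$ and $n'=p-1-n$. We apply \eqref{block} to $(2n')!$, and we apply $m!\,(p-1-m)!=(-1)^m(p-1)!/Z_m(-1)$ with $m=n$ and $m=2n+1$. The result is
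\begin{equation}\label{refl}
\binom{2n}n\binom{2n'}{n'}=-\frac{p\,Z_{p-2-2n}(1)\,Z_n(-1)^2}{(2n+1)\,Z_{2n+1}(-1)}.
\end{equation}

\section{Congruences for central binomial sums}\label{S3}

Let $w\not\equiv0,\pm1\pmod p$ be an integer, and put
$$
t=1-w^2,\qquad a_n=\binom{2n}n\Bigl(\frac t4\Bigr)^n,\qquad S(n)=a_0+\dots+a_n.
$$
Thus $t$ and $1-t$ are $p$-adic units, and $\sum a_nu^n=(1-tu)^{-1/2}$. We first separate the last base $p$ digit of the index, in the manner of Dwork \cite{Dw}.

\begin{lemma}\label{L2}
For $0\le n<p$ there are continuous functions $G_n,Q_n:\ZZ_p\to\ZZ_p$ such that, for all integers $K\ge0$,
$$
a_{pK+n}=a_KG_n(K),\qquad S(pK+n)=S(K)+a_KQ_n(K).
$$
Each of them is congruent modulo $p^r$ to a polynomial over $\ZZ_p$ of degree less than $r$.
\end{lemma}

\begin{proof}
Write $(1-tu)^p=1-tu^p+pE(u)$ with $E\in\ZZ[u]$. Then
$$
(1-tu)^{-1/2}=\sum_{m\ge0}p^mP_m(u)(1-tu^p)^{-m-1/2},\qquad P_m=\binom{-1/2}mE^m(1-tu)^{(p-1)/2},
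$$
where $P_m\in\ZZ_p[u]$ has degree less than $(m+1)p$. We divide by $1-u$, write $P_m(u)/(1-u)$ as $P_m(1)/(1-u)$ plus a polynomial, and keep the exponents congruent to $n$ modulo $p$. This gives
$$
\sum_KS(pK+n)X^K=\sum_{m\ge0}p^m\Bigl(\frac{P_m(1)}{1-X}+P_{m,n}(X)\Bigr)(1-tX)^{-m-1/2},
$$
with $P_{m,n}\in\ZZ_p[X]$ of degree at most $m$. Since $t$ and $1-t$ are units, partial fractions turn the right side into
$$
\kappa\,\frac{(1-tX)^{-1/2}}{1-X}+\sum_{l\ge0}b_l(1-tX)^{-l-1/2},\qquad b_l\in p^l\ZZ_p,
$$
where
$$
\kappa=\sum_m\frac{p^mP_m(1)}{(1-t)^m}=w^{p-1}\Bigl(1+\frac{pE(1)}{1-t}\Bigr)^{-1/2}=w^{p-1}\bigl(w^{2(p-1)}\bigr)^{-1/2}=1.
$$
The last equality holds because the binomial series selects the square root that is congruent to $1$ modulo $p$. Comparing coefficients, we obtain the second identity with
$$
Q_n(s)=\sum_{l\ge0}\frac{b_l}{(1/2)_l}\,(s+1/2)_l,
$$
where $(s)_l=s(s+1)\cdots(s+l-1)$. The valuation of $(1/2)_l$ is zero for $2l<p$, and is always at most $2l/(p-1)$. Hence the series converges uniformly, its terms lie in $\ZZ_p[s]$, and those with $l\ge r$ are divisible by $p^r$. The same argument without the factor $1/(1-u)$ gives $G_n$.
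\end{proof}

Call a pair of positive integers $(q,e)$ {\it admissible} if
$$
q\ \text{is odd},\qquad 20r\le q\le\sqrt p,\qquad p^e\equiv-1\pmod q.
$$
For the rest of this section fix such a pair, and put $N=p^e+1$ and $F=1-tx^q$. The polynomial $F$ is squarefree modulo $p$.

\begin{lemma}\label{L3}
The ideal class group of $\FF_p[x,y]/(y^2-F)$ is killed by $N$.
\end{lemma}

\begin{proof}
As $q$ is odd, this group is $J(\FF_p)$, where $J$ is the Jacobian of $y^2=F$. Since $q\mid N$, we have $\gcd(q,p-1)=1$, so $t=\tau^q$ for some $\tau\in\FF_p$. The Hermitian curve $X^N+Y^N=1$ covers our curve by $(x,y)=(X^{N/q}/\tau,Y^{N/2})$. It is maximal over $\FF_{p^{2e}}$ \cite[Chapter 6]{St}, so the Frobenius of that field acts on its Jacobian, and hence on $J$, as multiplication by $-p^e$. This Frobenius fixes the points of $J(\FF_p)$.
\end{proof}

Let $T$ be the ring of power series in $x$ over $\ZZ_p$ whose coefficients tend to zero, so that $T/p^rT=(\ZZ/p^r\ZZ)[x]$. Division with remainder by a monic polynomial is possible and unique in $T$. Every element of $T\setminus pT$ is a monic polynomial times a unit. Put
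$$
\RR=T[y]/(y^2-F),\qquad \PP=(x-1,\,y-w).
$$
Both $\RR$ and $\RR/p\RR$ are domains. For $g=A+By\in\RR\setminus p\RR$ let $\bar g=A-By$ and
\begin{equation}\label{D}
D(g)=y\,\frac d{dx}\log\frac g{\bar g}=\frac{2F(AB'-A'B)+ABF'}{A^2-B^2F}.
\end{equation}
We can write $D(g)$ uniquely as the sum of an element $\Pi(g)\in T$ and a proper fraction with monic denominator. Both $D$ and $\Pi$ turn products into sums and vanish on $T\setminus pT$. We extend them to quotients of elements of $\RR\setminus p\RR$.

\begin{proposition}\label{P1}
The ideal $\PP^N$ has a generator $f$ with the following properties. The product $f\bar f$ is $(x-1)^N$ times a unit of $T$, and
\begin{equation}\label{Df}
D(f)=\frac{Nw}{x-1}+\Pi(f).
\end{equation}
For every $s\ge1$ the degree of $\Pi(f)$ modulo $p^s$ is at most $Csq$, where $C$ is an absolute constant. Moreover, $\Pi(f)$ can be computed modulo $p^r$ in deterministic time $\Ot(eq)$.
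\end{proposition}

\begin{proof}
We use the ideals $I(U,V)=TU\oplus T(y-V)$, where $U,V\in\ZZ_p[x]$, $U$ is monic, $\deg V<\deg U$ and $W=(V^2-F)/U$ is a polynomial. For example, $\PP=I(x-1,w)$.

Let $\alpha,\beta\in\ZZ_p[x]$ be coprime modulo $p$, and choose $\gamma,\delta\in T$ with $\alpha\delta-\beta\gamma=1$. Then $g=\alpha U+\beta(y-V)$ and $g_1=\gamma U+\delta(y-V)$ form a basis of $I(U,V)$ over $T$. Multiplying out, we find $g\bar g=UU_1$ and $g_1\bar g=U(y-V_1)$, where
$$
U_1=\alpha^2U-2\alpha\beta V+\beta^2W,\qquad V_1=(\alpha\delta+\beta\gamma)V-\alpha\gamma U-\beta\delta W.
$$
Since $g\notin p\RR$, we have $U_1\notin pT$. Write $U_1$ as a monic polynomial $U_2$ times a unit, and let $V_2$ be the remainder of $V_1$ modulo $U_2$. Then
\begin{equation}\label{move}
I(U,V)=\frac g{U_1}\,I(U_2,V_2).
\end{equation}
Here $U_2\mid V_2^2-F$, because $TU_2\oplus T(y-V_2)=\bar g\,I(U,V)/U$ is an ideal. We need three operations on these ideals.

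(a) {\it Making $U$ coprime to $(x-1)F$ modulo $p$.} Take $\alpha=1$, and let $\beta$ lift the polynomial $cF/\gcd(F,U)$ over $\FF_p$, with $c\in\{1,2,3\}$. Work over $\overline\FF_p$. At a root of $F$ where $U\ne0$, we have $\beta=0$ and $U_1=U\ne0$. At a root where $U=0$, we have $V=0$ and $\beta W\ne0$, because the root is simple; thus $U_1\ne0$ again. At $x=1$ we have $V^2-UW=w^2\ne0$. So $U_1(1)$ is a nonzero polynomial in $c$ of degree at most two, and one of the three values of $c$ will do.

(b) {\it Squaring, and multiplying by $\PP$.} Let $U$ be coprime to $(x-1)F$ modulo $p$. Then $V$ is invertible modulo $U$, and one Newton step gives $\widetilde V\equiv V\pmod U$ with $\widetilde V^2\equiv F\pmod{U^2}$. The identity
$$
(y-\widetilde V)^2=F-\widetilde V^2-2\widetilde V(y-\widetilde V)
$$
shows that $I(U,V)^2=I(U^2,\widetilde V)$. This ideal is comaximal with $\PP$. Their product is therefore $I(U^2(x-1),\widehat V)$, where $\widehat V\equiv\widetilde V\pmod{U^2}$ and $\widehat V(1)=w$.

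(c) {\it Lowering the degree.} Let $d=\deg U>d_0=(q-1)/2$. Run the extended Euclidean algorithm on $U,V$ modulo $p$ up to the first remainder $\alpha U-\beta V$ of degree at most $(d+d_0)/2$. The cofactors are coprime, and $\deg\beta<(d-d_0)/2$. Hence $UU_1=(\alpha U-\beta V)^2-\beta^2F$ has degree at most $d+d_0$ modulo $p$. Lifting $\alpha,\beta$, we obtain \eqref{move} with $\deg U_2\le d_0$.

Now read the binary digits of $N$ from the top, and apply (a), (b), (c) at each digit. This maintains a relation $\PP^m=f_mI(U,V)$ with $\deg U\le d_0$, starting from $f_1=1$. For $\eta\in\{0,1\}$ we have
$$
\Pi(f_{2m+\eta})=2\Pi(f_m)+2\Pi(g_a)+\Pi(g_c),
$$
where $g_a,g_c$ are the elements $g$ used in (a) and (c), and $g_c=1$ if (c) is not needed. All lifts are chosen without raising degrees, so these elements are polynomials of degree $O(q)$. For each of them the denominator in \eqref{D} is a monic polynomial times a polynomial of degree $O(q)$ that is a nonzero constant modulo $p$. By the geometric series, the inverse of the latter has degree $O(sq)$ modulo $p^s$. This proves the degree bound for every $\Pi(f_m)$.

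The algorithm performs these steps modulo $p^r$ and stores only $U$, $V$ and $\Pi(f_m)$. B\'ezout relations and modular inverses are found modulo $p$ and lifted by the geometric series. To find $U_2$, start from $U_1\equiv cU_2\pmod p$ with $c$ constant, and repeatedly add to $U_2$ the remainder of $U_1/c$ modulo $U_2$. Each repetition gains one power of $p$. By (i), each of the $O(e\log p)$ digits costs $\Ot(q)$.

At the end $\PP^N=f_NI(U,V)$. By Lemma~\ref{L3}, the reduction of $I(U,V)$ modulo $p$ has a generator $A+By$. Its norm $A^2-B^2F$ has degree $\deg U<q$, which forces $B=0$ since $q$ is odd. Then $A$ divides $y-V$, so $A$ is constant and $U=1$. Thus $f=f_N$ generates $\PP^N$. The claim about $f\bar f$ follows from $\PP\bar\PP=(x-1)$.

It remains to prove \eqref{Df}. Put $\rho=(x^q-1)/(x-1)$. The element $y-w\in\PP$ has norm $t(x-1)\rho$, and \eqref{D} gives $D(y-w)=w/(x-1)+w\rho'/\rho$. Write $(y-w)^N=fh$ with $h\in\RR$. Then $h\bar h$ is $\rho^N$ times a unit, so
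$$
D(f)-\frac{Nw}{x-1}=Nw\,\frac{\rho'}\rho-D(h)
$$
lies in both $T[1/(x-1)]$ and $T[1/\rho]$. Since $\rho(1)=q$ is a unit, it lies in $T$.
\end{proof}

For $0<i<q$ write $ip=qn_i+i^*$ with $0<i^*<q$. Then $n_{q-i}=p-1-n_i$ and $(q-i)^*=q-i^*$. Also $n_i\le(p-3)/2$ when $i<q/2$.

\begin{theorem}\label{T2}
There are $\lambda_1,\dots,\lambda_{q-1}\in\ZZ_p$ such that
\begin{equation}\label{main}
Q_{n_i}(-i/q)+\lambda_{i^*}G_{n_i}(-i/q)\equiv\lambda_i\pmod{p^r}\qquad(0<i<q).
\end{equation}
They can be computed modulo $p^r$ in deterministic time $\Ot(eq)$, and $p\mid\lambda_i$ for $i>q/2$.
\end{theorem}

\begin{proof}
Map $\RR$ to $\ZZ_p[[x]]$ so that $1/y=\sum a_nx^{qn}$. By Proposition~\ref{P1}, $f$ and $\bar f$ become units. Hence (iii) applies to the coefficients of
$$
\sum_Mc_Mx^M=-\frac x{Nw}\,\frac d{dx}\log\frac f{\bar f}=\frac x{(1-x)y}+\frac1y\sum_{n\ge1}\pi_nx^n,
$$
where $\sum\pi_nx^n=-x\Pi(f)/(Nw)$. The degree bound gives $v(\pi_{i+qm})\ge m/C-1$.

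We lower the exponents in the last sum as in \cite{Ke}. The identity
$$
x\frac d{dx}(x^ny)=\frac{nx^n-(n+q/2)\,t\,x^{n+q}}y
$$
gives, by induction on $m$,
$$
\frac{x^{i+qm}}y=\mu_{i,m}\frac{x^i}y+x\frac d{dx}(h_{i,m}y),\qquad
\mu_{i,m}=\prod_{l<m}\frac{2(i+ql)}{(2i+q+2ql)\,t}.
$$
Here $d_mh_{i,m}\in\ZZ_p[x]$ for $d_m=\prod_{l<m}(2i+q+2ql)$. Each factor of $d_m$ is less than $q(2m+1)$, so $d_m$ is a unit if $2m+1\le\sqrt p$. For larger $m$,
$$
v(\pi_{i+qm}/d_m)\ge\frac mC-1-\frac m{p-1}-\log_p\bigl(q(2m+1)\bigr)\ge\frac m{2C}\ge r.
$$
Consequently $\sum_m\pi_{i+qm}h_{i,m}$ converges in $T$, and
$$
\lambda_i=\sum_{m\ge0}\pi_{i+qm}\mu_{i,m}
$$
converges in $\ZZ_p$. Only the terms with $m<C(r+1)$ matter modulo $p^r$, which gives the time bound. Since $x\,d/dx$ multiplies the coefficient of $x^M$ by $M$, we obtain
\begin{equation}\label{cM}
c_M\equiv S(K)+\lambda_ia_K\pmod{M\ZZ_p}\qquad\text{for }M=qK+i.
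\end{equation}

Let $R\ge2r$ be a multiple of $2e$. Take $M=ip^R$ and $K=i(p^R-1)/q$. Then $M=qK+i$ and $pM=q(pK+n_i)+i^*$. By (iii), \eqref{cM} and Lemma~\ref{L2},
\begin{equation}\label{beforediv}
a_K\bigl(Q_{n_i}(K)+\lambda_{i^*}G_{n_i}(K)-\lambda_i\bigr)\equiv0\pmod{p^R}.
\end{equation}
By Legendre's formula, $v(a_K)$ is the number of $s\ge1$ with fractional part $\{K/p^s\}\ge1/2$. No $s>R$ contributes, and for $s\le R$ we have
$$
\{K/p^s\}=\{ip^{R-s}/q\}-i/(qp^s).
$$
As $p^e\equiv-1\pmod q$, exactly half of the $R$ numbers $\{ip^{R-s}/q\}$ are less than $1/2$. Hence $v(a_K)\le R/2\le R-r$. We divide \eqref{beforediv} by $a_K$ and use $K\equiv-i/q\pmod{p^R}$. This gives \eqref{main}.

Finally let $i>q/2$, so that $p/2<n_i<p$. By Lemma~\ref{L2} with $r=1$, the functions $G_{n_i}$ and $Q_{n_i}$ are constant modulo $p$. Their values at $0$ are $a_{n_i}\equiv0$ and $S(n_i)-1\equiv(1-t)^{(p-1)/2}-1\equiv0$. Thus $p\mid\lambda_i$.
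\end{proof}

\section{Computation of factorials}\label{S4}

We now eliminate $Q$ from $r+1$ neighbouring congruences \eqref{main}. What remains is a linear equation for one central binomial coefficient.

\begin{proposition}\label{P2}
Let $r\ge3$. Given an admissible pair $(q,e)$ and $0\le n<p/2$, a Las Vegas algorithm computes $\binom{2n}n$ modulo $p^{r-2}$ in expected time $\Ot(eq+\sqrt{p/q})$.
\end{proposition}

\begin{proof}
Since $q+\sqrt{p/q}\ge p^{1/3}$, we may use Corollary~\ref{C1} a bounded number of times.

Choose $2r+1$ consecutive integers $i$ in $[1,(q-1)/2]$ at distance $O(1)$ from $nq/p$. For some $r+1$ of them, the numbers $i^*$ lie on the same side of $q/2$. If this is the lower side, replace each of these $i$ by $q-i$. We obtain indices $i_0<\dots<i_r$, all on one side of $q/2$, with
$$
i_r-i_0\le2r\qquad\text{and}\qquad i_m^*>q/2\quad(0\le m\le r).
$$
Put $\nu=n_{i_0}$. One of $\nu$ and $p-1-\nu$ is at most $(p-3)/2$ and differs from $n$ by $O(p/q)$. By \eqref{refl} and (ii), it is enough to find $\binom{2\nu}\nu$ modulo $p^{r-1}$.

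Choose $w\in\{2,\dots,p-2\}$ at random, and compute the $\lambda_i$ of Theorem~\ref{T2}. Write $2\nu=\eta p+\nu'$ with $\eta\in\{0,1\}$ and $0\le\nu'<p$, so that $v(a_\nu)=\eta$. Put $\widetilde G=G_\nu/a_\nu$. By \eqref{block}, for integers $K\ge0$,
$$
\widetilde G(K)=\Bigl(\frac t4\Bigr)^{(p-1)K}(2K+1)^\eta\,
\frac{Z_{\nu'}(2K+\eta)\prod_{l<2K+\eta}Z_{p-1}(l)}{Z_{\nu'}(\eta)\,Z_\nu(K)^2\prod_{l<K}Z_{p-1}(l)^2}.
$$
By continuity, $\widetilde G(s)\equiv(2s+1)^\eta\pmod p$ for all $s\in\ZZ_p$. Corollary~\ref{C1} gives $\widetilde G(0),\dots,\widetilde G(r-1)$. By Lemma~\ref{L2}, Lagrange interpolation then gives any value of $\widetilde G$ modulo $p^{r-1}$.

The recurrences for $a_l$ and $S(l)$ show that, for $\nu\le l<p$,
$$
G_l(s)=G_\nu(s)u_l(s),\qquad Q_l(s)=Q_\nu(s)+G_\nu(s)\sum_{j=\nu+1}^lu_j(s),
$$
where
$$
u_l(s)=t^{l-\nu}\prod_{j=\nu}^{l-1}\frac{ps+j+1/2}{ps+j+1}.
$$
Put $s_m=-i_m/q$ and $\omega_m=\prod_{m'\ne m}(i_m-i_{m'})^{-1}$. The $\omega_m$ are units, and $\sum_m\omega_mP(s_m)=0$ for every polynomial $P$ of degree less than $r$. By Lemma~\ref{L2}, the term $Q_\nu$ therefore disappears when we add the congruences \eqref{main} with these weights. We are left with
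\begin{equation}\label{solve}
a_\nu\Sigma\equiv\sum_{m=0}^r\omega_m\lambda_{i_m}\pmod{p^r},
\end{equation}
where
$$
\Sigma=\sum_{m=0}^r\omega_m\widetilde G(s_m)\Bigl(\sum_{l=\nu+1}^{n_{i_m}}u_l(s_m)+\lambda_{i_m^*}u_{n_{i_m}}(s_m)\Bigr).
$$
The sums and products here have length $O(p/q)$, so (ii) gives $\Sigma$ modulo $p^{r-1}$ in time $\Ot(\sqrt{p/q})$. If $p\nmid\Sigma$, then \eqref{solve} determines $a_\nu$, and hence $\binom{2\nu}\nu$, modulo $p^{r-1}$. Otherwise we choose a new $w$.

To bound the chance of failure, recall that $p\mid\lambda_{i_m^*}$ for every $m$. Thus
$$
\Sigma\equiv\sum_{m=0}^r\omega_m\Bigl(1-\frac{2i_m}q\Bigr)^\eta\sum_{l=\nu+1}^{n_{i_m}}t^{l-\nu}\prod_{j=\nu}^{l-1}\frac{j+1/2}{j+1}\pmod p.
$$
The right side is a polynomial in $t$ whose coefficients do not depend on $w$. Its highest term comes only from $m=r$, $l=n_{i_r}$. The coefficient of that term is a unit: indeed $0<|q-2i_r|<p$, and $j=(p-1)/2$ does not occur because the $i_m$ lie on one side of $q/2$. The degree is at most $2rp/q+1\le p/10+1$. So at most $p/5+2$ of the $p-3$ values of $w$ fail, and the expected number of trials is less than two.
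\end{proof}

To find admissible pairs we quote two analytic results.
\begin{enumerate}
\item[(iv)] (Burgess \cite{Bu}) Fix $\varepsilon>0$. For a nonprincipal character $\chi$ to a cubefree modulus $m\to\infty$, we have $\sum_{n\le X}\chi(n)=o(X)$ uniformly for $X\ge m^{1/4+\varepsilon}$.

\item[(v)] (\cite{OAI}) No Dirichlet $L$-function has a zero with real part greater than $7/8$. By the explicit formula it follows that, for every character $\chi$ modulo $m$,
$$
\sum_{\ell\le X,\ \ell\text{ prime}}\chi(\ell)\log\ell=\delta_\chi X+O\bigl(X^{7/8}\log^2(mX)\bigr),
$$
where $\delta_\chi$ is $1$ for the principal character and $0$ otherwise.
\end{enumerate}

\begin{lemma}\label{L4}
An admissible pair with $eq+\sqrt{p/q}\le2p^{4/9}$ can be found in time $\Ot(p^{2/9})$; this does not use {\rm(v)}. Using {\rm(v)}, for fixed $0<\varepsilon<1/6$ one can find in time $O(p^\varepsilon)$ an admissible pair with $eq+\sqrt{p/q}\le p^{1/3+\varepsilon}$.
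\end{lemma}

\begin{proof}
Let $\chi(n)$ be the Jacobi symbol $\bigl(\frac pn\bigr)$ for odd $n$, and $0$ for even $n$. This is a nonprincipal character modulo $4p$. Put $X=p^{0.26}$. By (iv), there are $(1/4+o(1))X$ integers $n\le X$ with $\chi(n)=-1$. Only $(\log1.17+o(1))X<X/5$ integers up to $X$ have a prime factor greater than $p^{2/9}$. Hence $\chi(\ell)=-1$ for some odd prime $\ell\le p^{2/9}$, which we find by trial. Let $q$ be the largest power of $\ell$ not exceeding $p^{2/9}$, and let $e=\varphi(q)/2$. Then $q>p^{1/9}$ and $p^e\equiv-1\pmod q$. This proves the first claim.

For the second we use Prachar's pigeonhole argument, as in \cite{APR}. Put $X=p^{\varepsilon/3}$, and let $P$ be the product of the first $\lceil2\log_2\log p\rceil$ odd primes. Then $P=p^{o(1)}$, and $P$ has at least $\log^2p$ divisors. For $d\mid P$ consider the primes $\ell$ with
$$
\ell\le2dX,\qquad \ell\equiv1\!\!\pmod d,\qquad \ell\equiv3\!\!\pmod4,\qquad\chi(\ell)=-1.
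$$
The product of $\chi$ with any character modulo $4d$ is nonprincipal. So by (v), the sum of $\log\ell$ over these primes is
$$
\frac{dX}{2\varphi(d)}+O\bigl((dX)^{7/8}\log^2p\bigr)\ge\frac X3.
$$
There are thus at least $X/(3\log p)$ of them, each of the form $2dm+1$ with odd $m<X$. It follows that some $m$ occurs for at least $\frac13\log p$ divisors $d$. We find such an $m$ by trial in time $\Ot(X)$.

The corresponding primes $\ell=2dm+1$ are distinct, so their product is at least $\lceil\frac13\log p\rceil!>p$. Multiply them one at a time until the product $q$ first exceeds $p^{1/3}$, and put $e=Pm$. By Euler's criterion, $p^e=(p^{dm})^{P/d}\equiv-1$ modulo each $\ell$, and hence modulo $q$. Finally $q\le2PXp^{1/3}\le\sqrt p$ and $eq\le2P^2X^2p^{1/3}=p^{1/3+2\varepsilon/3+o(1)}$.
\end{proof}

\begin{theorem}\label{T3}
Fix $r\ge1$ and $\varepsilon>0$. There is a Las Vegas algorithm which, given a prime $p$ and $0\le n<p$, computes $n!$ modulo $p^r$ in expected time $O(p^{1/3+\varepsilon})$. Without appeal to {\rm(v)}, the same holds with expected time $\Ot(p^{4/9})$.
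\end{theorem}

\begin{proof}
Let $m=\lfloor n/2\rfloor$. Then $n!$ equals $\binom{2m}m\,m!^2$ if $n$ is even, and $n\binom{2m}m\,m!^2$ if $n$ is odd. Iterating, we need $O(\log p)$ central binomial coefficients with index less than $p/2$. They are supplied by Proposition~\ref{P2} and Lemma~\ref{L4}, applied with $r+2$ in place of $r$ and with a smaller $\varepsilon$.
\end{proof}

\begin{corollary}
Morita's gamma function $\Gamma_p$ can be evaluated modulo $p^r$ at any point of $\ZZ_p$ within the bounds of Theorem~\ref{T3}. So can $m!$ modulo $p^r$ for any $m<p^r$.
\end{corollary}

\begin{proof}
The residue of $\Gamma_p(s)$ depends only on $s$ modulo $p^r$, so let $s=m+1$ with $m=pK+n<p^r$ and $0\le n<p$. Then $\Gamma_p(s)=(-1)^sm!/(p^KK!)$. In view of \eqref{block}, Corollary~\ref{C1} and Theorem~\ref{T3}, it remains to find
$$
\prod_{l<K}Z_{p-1}(l)\equiv\exp\Bigl(\sum_{j=1}^{r-1}\frac{(-1)^{j-1}}j\,p^jH_{p-1}(j)\sum_{l<K}l^j\Bigr)\pmod{p^r}.
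$$
The power sums are polynomials in $K$, and Theorem~\ref{T1} gives the rest. The factor $p^KK!$ vanishes modulo $p^r$ unless $K<r$.
\end{proof}

\section{Two classical special cases}\label{S5}

The Wolstenholme test needs only Section~\ref{S2}, so it involves neither random choices nor (iv) and (v). Let $E_n$ denote the Euler numbers.

\begin{theorem}
Whether a given prime $p$ is a Wolstenholme prime can be decided in deterministic time $\Ot(p^{1/3})$. The same time suffices to compute $E_{p-3}$ modulo $p$, and $B_{p-k}$ modulo $p$ for any fixed odd $k\ge3$.
\end{theorem}

\begin{proof}
We have $\binom{2p-1}{p-1}=Z_{p-1}(1)$, so the first claim is Corollary~\ref{C1} with $r=4$. The others follow from Theorem~\ref{T1} and the congruences of Glaisher (see \cite[Theorem 5.1]{Su}) and E.~Lehmer \cite{Le},
\begin{align*}
H_{p-1}(k-1)&\equiv\frac{k-1}k\,pB_{p-k}\pmod{p^2}&&(p>k+1),\\
H_{\lfloor p/4\rfloor}(2)&\equiv4(-1)^{(p-1)/2}E_{p-3}\pmod p&&(p>3).\qedhere
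\end{align*}
\end{proof}

\begin{theorem}
For every prime $p$, the Wilson quotient $((p-1)!+1)/p$ can be computed modulo $p^r$ by a Las Vegas algorithm in expected time $O(p^{1/3+\varepsilon})$, or $\Ot(p^{4/9})$ without appeal to {\rm(v)}. In particular, the same time suffices to decide whether $p$ is a Wilson prime.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{T3} with $n=p-1$ and precision $p^{r+1}$.
\end{proof}

These are asymptotic bounds for a single prime. For a search through all primes up to a limit, the average polynomial time method of \cite{CGH} remains faster. Our algorithms also use the prime $p$ explicitly, so they do not compute factorials modulo an integer of unknown factorization.

\end{document}
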